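\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
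\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Vortex sheets with transport noise]{Well-posedness of vortex sheets with tangential transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Without surface tension, the motion of the interface between two ideal fluids is ill-posed in Sobolev spaces, owing to the Kelvin--Helmholtz and Rayleigh--Taylor instabilities. We ask whether noise can take the place of surface tension. In two dimensions, we let the vorticity slide along the interface with a white-in-time velocity of amplitude $\ep$. This noise keeps the interface sharp and acts isometrically on every Sobolev space. We prove that the resulting problem is locally well-posed for every $\ep>0$, for all densities and either direction of gravity, and for every embedded periodic sheet whose tangent angle and strength are in $H^m$, $m\geq3$. With high probability, a perturbation of size $\delta$ of a flat sheet exists for a time of order at least $\ep^2\log(1/\delta)$. For analytic data, the solutions converge to the deterministic vortex sheet as $\ep\to0$.
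\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let two streams of an ideal planar fluid slide past one another along a horizontal line, with a jump $\bar\ga\neq0$ in the tangential velocity. Write $\theta$ for the tangent angle of a slightly perturbed interface and $\ga$ for the density of the vorticity that it carries. The linearized Euler equations are
\begin{equation}\label{eq:KH}
\p_t\theta=\tfrac12\La\ga,\qquad \p_t\ga=\tfrac12\bar\ga^2\La\theta,\qquad \La\coloneqq|\p_\al|,
\end{equation}
so the $k$-th Fourier mode grows like $e^{|\bar\ga k|t/2}$. This is the Kelvin--Helmholtz instability. The rate is unbounded in $k$, and the Cauchy problem is therefore ill-posed in every Sobolev space. Gravity does not help at high frequencies. If the heavier fluid is on top, it adds the Rayleigh--Taylor instability.

The nonlinear problem behaves no better. Analytic data have local solutions \cite{SSBF81,SS85}, but curvature singularities can form in finite time \cite{Moo79,DR88,CO89}, and the problem is ill-posed in Sobolev spaces \cite{Ebi88,CO89}. Moreover, a mildly regular sheet of nonvanishing strength between fluids of equal density is necessarily analytic \cite{Leb02,Wu06}. We refer to \cite{KL05} for unequal densities and to \cite{BL10} for a survey. The known ways to obtain a Sobolev theory for the sharp interface add a restoring force, such as surface tension \cite{Amb03,SZ11,Lan13} or a sufficiently strong magnetic field \cite{SWZ18}.

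Noise is another natural candidate. Transport noise restores uniqueness for linear transport equations \cite{FGP10} and prevents the collapse of point vortices \cite{FGP11}. If it is spatially rough, it gives uniqueness for the two-dimensional Euler equations with unbounded $L^p$ vorticity \cite{CM23,JL24,BG26}, a class which does not contain sheets. For sheets, Brze\'zniak and Maurelli \cite{BM19} extended Delort's existence theorem \cite{Del91} to transport noise. Their weak solutions are not known to be unique or to remain concentrated on a curve. Flandoli, Morlacchi, and Papini \cite{FMP23} tested the effect of small-scale transport noise on the Kelvin--Helmholtz instability numerically. They observed a delay, which comes with a thickening of the layer.

There are also results for other equations. An It\^o noise of the form $|\nabla|^su\,dW$ yields global Gevrey solutions of active scalar equations with high probability \cite{BNSW20,RS21}, and it makes the inviscid primitive equations well-posed in Gevrey classes \cite{HLL24}. Closest to our mechanism is the work of Bernardi and Lanconelli \cite{BeLa26}. They showed that a linear, weakly hyperbolic $2\times2$ system with constant coefficients becomes well-posed in $H^\infty$, in mean square, when Stratonovich transport noise acts on one component. None of these works produces an interface of finite regularity, and the following problem appears to have remained open.

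\begin{ques}\label{ques}
Can an arbitrarily weak transport noise, which keeps the interface sharp, make the vortex sheet problem well-posed in Sobolev spaces?
\end{ques}

\subsection{Problem formulation}
The upper and lower fluids have densities $\rho_+,\rho_-\geq0$, not both zero. We let $A\coloneqq\frac{\rho_--\rho_+}{\rho_-+\rho_+}\in[-1,1]$ be the Atwood number and $g\in\R$ the acceleration of gravity. Both flows are irrotational and $2\pi$-periodic in the horizontal direction, and there is no surface tension. We identify the plane with $\mathbb{C}$, put $a\cdot b\coloneqq\Re(\bar ab)$, and write $\av{f}$ for the mean of $f$ over $\T\coloneqq\R/2\pi\mathbb{Z}$.

The interface is a curve $z(\al)$ with $z(\al+2\pi)=z(\al)+2\pi$, parametrized with constant speed $\ell=|z_\al|$. It carries the vorticity $\ga(\al)\,d\al$. The average $w$ of the two traces of the velocity is given by the Birkhoff--Rott integral
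\begin{equation}\label{eq:BR}
\bar w=\frac1{2i}\Bc\ga,\qquad \Bc h(\al)\coloneqq\frac1{2\pi}\,\mathrm{p.v.}\!\int_\T h(\be)\cot\frac{z(\al)-z(\be)}2\,d\be .
\end{equation}
The kinematic condition and the continuity of the pressure take the classical form \cite{BMO82,HLS94,Amb03}
\begin{align}
\p_tz&=w+cz_\al,\label{eq:kin}\\
\p_t\big(\ga+2Aw\cdot z_\al\big)&=\p_\al\Big(c\ga+2A\Big(\frac{|w|^2}2+c\,w\cdot z_\al-\frac{\ga^2}{8\ell^2}-g\Im z\Big)\Big).\label{eq:dyn}
\end{align}
Here $c$ is the real function of mean zero which keeps the speed independent of $\al$, namely
\begin{equation}\label{eq:c}
c_\al=\av{\Re\xi}-\Re\xi,\qquad \xi\coloneqq w_\al/z_\al .
\end{equation}

Up to translation, the curve is determined by the mean-free part $\theta$ of its tangent angle, through
\begin{equation}\label{eq:z}
z_\al=e^{i\theta}/\av{e^{i\theta}},\qquad \ell=|\av{e^{i\theta}}|^{-1}.
\end{equation}
Our unknown is thus $u=(\theta,\ga)$, in the space $X^m\coloneqq\{(\theta,\ga)\in H^m(\T;\R^2):\av\theta=0\}$. To measure how far the curve is from intersecting itself, we set
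\begin{equation}\label{eq:q}
q(\al,\be)\coloneqq\frac{\sin\frac12(z(\al)-z(\be))}{\sin\frac12(\al-\be)},\qquad [u]\coloneqq\|u\|_{H^2}+\ell+\|1/q\|_{L^\infty(\T^2)} .
\end{equation}
Let $\Oc_M\coloneqq\{u\in X^2:[u]\leq M\}$ and $\Oc\coloneqq\bigcup_M\Oc_M$. Then $u\in\Oc$ precisely when the curve is defined and embedded. It need not be a graph. As we show in Section~\ref{sec:str}, equations \eqref{eq:kin}--\eqref{eq:dyn} can be solved for the time derivatives, which gives a system $\p_tu=\Nc(u)=(F(u),G(u))$ on $\Oc$.

Now let $W$ be a standard real Brownian motion on a filtered probability space satisfying the usual conditions, and let $\ep>0$. We displace the vorticity along the sheet by the Stratonovich noise $\ep z_\al\circ dW$. That is, we consider
\begin{equation}\label{eq:zspde}
dz=(w+cz_\al)\,dt+\ep z_\al\circ dW,\qquad d\ga=G\,dt .
\end{equation}
For equal densities, this says that each vortex element keeps its circulation and moves by $w\,dt+\ep z_\al\circ dW$. In terms of $u$, and with $\Pi(\theta,\ga)\coloneqq(\theta,0)$, the equation is
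\begin{equation}\label{eq:spde}
du=\Nc(u)\,dt+\ep\,\Pi u_\al\circ dW .
\end{equation}

We write time as a superscript and put $\Gamma_y(\theta,\ga)\coloneqq(\theta(\cdot+y),\ga)$ for $y\in\R$. By It\^o's formula for each Fourier coefficient, \eqref{eq:spde} is equivalent to
\begin{equation}\label{eq:mild}
u^t=\Gamma_{\ep W^t}\Big(u^0+\int_0^t\Gamma_{-\ep W^s}\,\Nc(u^s)\,ds\Big).
\end{equation}
A \emph{solution in $X^m$} is a pair $(u,\tau)$ with the following properties. The stopping time $\tau>0$ is the increasing limit of stopping times strictly smaller than $\tau$. The process $u$ is adapted, has paths in $C([0,\tau);\Oc\cap X^m)$, and satisfies \eqref{eq:mild} on $[0,\tau)$.

\begin{remark}
The noise does not displace the interface as a set. The curve $z^t(\cdot-\ep W^t)$ is $C^1$ in time and moves with the normal velocity of the fluids, exactly as in the Euler equations. The noise is nevertheless not a reparametrization, because it shifts $z$ and leaves $\ga$ in place. The maps $\Gamma_y$ preserve the total circulation, the quantity $[u]$, and all Sobolev norms of $u$. They do not in general preserve the kinetic energy.
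\end{remark}

To see why such a noise can help, add $\ep\theta_\al\circ dW$ to the first equation of \eqref{eq:KH}. For a fixed mode $k\neq0$, the moments $m_1\coloneqq\E(\bar\ga^2|\hat\theta|^2+|\hat\ga|^2)$ and $m_2\coloneqq\bar\ga\,\E\Re(\hat\theta\,\overline{\hat\ga})$ satisfy
\[
\dot m_1=2\bar\ga|k|\,m_2,\qquad \dot m_2=\tfrac12\bar\ga|k|\,m_1-\tfrac12\ep^2k^2m_2 .
\]
Only the correlation $m_2$ is damped, but this suffices. The growth rate $\mu_k>0$ solves $\mu_k(\mu_k+\frac12\ep^2k^2)=\bar\ga^2k^2$, whence
\begin{equation}\label{eq:rate}
\sup_k\mu_k=\lim_{|k|\to\infty}\mu_k=2\bar\ga^2/\ep^2 .
\end{equation}

\subsection{Statement of main results}
Throughout, $A\in[-1,1]$ and $g\in\R$ are arbitrary. Our first theorem answers Question~\ref{ques} affirmatively in two dimensions.

\begin{thm}\label{thm:main}
Let $\ep>0$, let $m\geq3$ be an integer, and let $u^0\in\Oc\cap X^m$. Then \eqref{eq:spde} has a solution $(u,\tau_*)$ in $X^m$ with initial datum $u^0$ and the following properties.
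\begin{enumerate}
\item[(i)] If $(u',\tau')$ is a solution in $X^3$ with the same datum, then almost surely $\tau'\leq\tau_*$ and $u'=u$ on $[0,\tau')$. In particular, $\tau_*$ does not depend on $m$.
\item[(ii)] Almost surely on $\{\tau_*<\infty\}$, we have $\limsup_{t\uparrow\tau_*}[u^t]=\infty$.
\item[(iii)] If $u_j^0\to u^0$ in $X^m$, then the corresponding solutions $(u_j,\tau_{*,j})$ satisfy, for all $T,\delta>0$,
\[
\PP\Big(T<\tau_*\wedge\tau_{*,j}\ \text{ and }\ \sup_{t\leq T}\|u_j^t-u^t\|_{H^m}<\delta\Big)\longrightarrow\PP(T<\tau_*).
\]
\item[(iv)] There is a constant $C$, depending only on $A$, $g$, $[u^0]$, and $\|u^0\|_{H^3}$, such that
\[
\PP(\tau_*\leq t)\leq Ct^2e^{C(1+\ep^{-2})t}\qquad\forall t>0 .
\]
\end{enumerate}
\end{thm}

To our knowledge, this is the first Sobolev well-posedness theorem for the Kelvin--Helmholtz problem in which no restoring force or smoothing of the velocity is added. No smallness, sign, or stability condition is placed on the data. The theorem covers the Rayleigh--Taylor problem $Ag<0$, including the one-fluid case $|A|=1$.

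Near a flat sheet, the bound \eqref{eq:rate} persists at the nonlinear level, for weak and strong noise alike.

\begin{thm}\label{thm:flat}
Let $\bar u=(0,\bar\ga)$ with $\bar\ga\in\R$. There is a constant $C=C(A,g,\bar\ga)$ such that for all $\ep>0$, $u^0\in\Oc\cap X^3$, and $t>0$,
\[
\PP(\tau_*\leq t)\leq C(1+\ep^4)\,e^{Ct/\ep^2}\,\|u^0-\bar u\|_{H^2}^2 .
\]
\end{thm}

Thus a perturbation of size $\delta<1$ in $H^2$ exists up to time $C^{-1}\ep^2\log(1/\delta)$ with probability at least $1-C(1+\ep^4)\delta$. Without noise, arbitrarily small perturbations can become singular arbitrarily soon \cite{CO89}. Our last result shows that the Euler dynamics are recovered when the noise is removed.

\begin{thm}\label{thm:zero}
Let $u^0\in\Oc$ be real analytic. There exist $T_0>0$, an analytic solution $u_{\mathrm E}$ of $\p_tu=\Nc(u)$ on $[0,T_0]$ with datum $u^0$, and constants $C_m$, such that for every $\ep>0$, almost surely, $\tau_*>T_0$ and
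\[
\sup_{t\leq T_0}\|u^t-u_{\mathrm E}^t\|_{H^m}\leq C_m\,\ep\sup_{t\leq T_0}|W^t|\qquad\forall m\geq3 .
\]
\end{thm}

\begin{remark}
The noise makes the growth rate finite but does not make it vanish. By \eqref{eq:rate}, the rate $\ep^{-2}$ in Theorem~\ref{thm:flat} has the order of the true mean-square growth rate of the linearization, and we make no claim of global existence. We also do not treat three-dimensional sheets, or noise coefficients prescribed independently of the interface.
\end{remark}

\subsection{Comments on proof}
The proof of Theorem~\ref{thm:main} has two main steps.

The first is deterministic. In the angle--arclength variables of Hou, Lowengrub, and Shelley \cite{HLS94}, and following the decomposition of the Birkhoff--Rott integral used by Ambrose \cite{Amb03}, we show that
\[
\p_t\theta=c\,\theta_\al+\frac1{2\ell^2}\La\ga+\cdots,\qquad
\p_t\ga=\Big(c-\frac{A\ga}{\ell^2}\Big)\ga_\al+\frac{\ga^2}{2\ell^2}\La\theta+\cdots,
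\]
where the omitted terms lose no derivatives. The essential point is that $\La$ does not occur on the diagonal, where the noise could not affect it. We give a complete proof, since we need remainder bounds which are linear in the highest norm.

The second step is an energy estimate. If $v=(v_1,v_2)$ is a derivative of $u$, then the only dangerous term in $\frac{d}{dt}\|v\|_{L^2}^2$ is $2(\La v_1,bv_2)$, where $b=(1+\ga^2)/2\ell^2$. We add to the energy the lower-order quantity $4\ep^{-2}(\La^{-1}v_1,bv_2)$, restricted to high frequencies. The noise acts only on $v_1$, and its It\^o correction $\frac12\ep^2\p_\al^2$ turns this quantity into exactly the negative of the dangerous term. Every other new term pairs $\La^{-1}$ with at most one derivative and is therefore bounded.

Removing a linear noise by a random Fourier multiplier, and drawing damping from the It\^o correction, are techniques of Buckmaster et al.\ \cite{BNSW20} and of Rosenzweig and Staffilani \cite{RS21}. In those works the solution itself is damped, an effect which is lost in the Stratonovich form. Here only a correlation is damped, as in the moment equations of \cite{BeLa26} and in the stabilization of linear systems by noise \cite{ACW83}. Our corrector, which is in the spirit of the perturbed test function method \cite{PSV77}, makes this effect available for variable, solution-dependent coefficients. The proof of continuous dependence follows Kato \cite{Kat75}. For Theorem~\ref{thm:zero} we use exponential Fourier weights with a radius linear in time, as in \cite{FT89,BNSW20,RS21}.

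\subsection{Organization of article}
Section~\ref{sec:pre} fixes notation and collects Fourier estimates. Section~\ref{sec:str} identifies the principal part of $\Nc$. In Section~\ref{sec:lwp} we prove the energy estimate and then Theorem~\ref{thm:main}. Section~\ref{sec:life} contains the proofs of Theorems~\ref{thm:flat} and~\ref{thm:zero}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
We write $(f,h)\coloneqq\av{f\cdot h}$ for the inner product of $L^2(\T)$ and $\|\cdot\|$ for its norm. The Hilbert transform
\[
\Hb h(\al)\coloneqq\frac1{2\pi}\,\mathrm{p.v.}\!\int_\T h(\be)\cot\frac{\al-\be}2\,d\be
\]
has symbol $-i\operatorname{sgn}k$, so that $\Hb\p_\al=\La$ and $\Hb\La=-\p_\al$. Negative powers of $\p_\al$ and $\La$ annihilate constants. We set $D\coloneqq1+\p_\al$ and normalize $\|f\|_{H^m}=\|D^mf\|$. The projection onto frequencies $|k|\leq N$ is $P_N$, and $I_n\coloneqq n^2(n+\La)^{-2}$, $n\geq1$, is our mollifier.

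Constants may depend on $A$, $g$, $m$, and $M$. They do not depend on $\ep$, $N$, $n$, or time unless we say so. For a continuous path $u$ in $\Oc$, we let $\tau_M(u)\coloneqq\inf\{t:[u^t]\geq M\}$.

\subsection{Product and commutator estimates}

\begin{lemma}\label{lem:four}
Let $m\geq2$ be an integer. On $\T$ or $\T^2$, for $j\in\{0,1\}$,
\begin{equation}\label{eq:prod}
\|ah\|_{H^{m-j}}\lesssim\|a\|_{H^m}\|h\|_{H^{2-j}}+\|a\|_{H^2}\|h\|_{H^{m-j}} .
\end{equation}
On $\T$,
\begin{align}
\|[\Hb,a]h\|_{H^m}&\lesssim\|a\|_{H^m}\|h\|_{H^1},\label{eq:commH}\\
\|[D^m,a]h\|&\lesssim\|a\|_{H^m}\|h\|_{H^1}+\|a\|_{H^2}\|h\|_{H^{m-1}},\label{eq:commD}\\
\|[I_n,a]h\|&\lesssim\|a\|_{H^2}\|(n+\La)^{-1}h\|.\label{eq:commI}
\end{align}
Finally,
\begin{equation}\label{eq:dd}
\Big\|\frac{Z(\al)-Z(\be)}{e^{i\al}-e^{i\be}}\Big\|_{H^m(\T^2)}\lesssim\|Z\|_{H^{m+1}(\T)} .
\end{equation}
\end{lemma}

\begin{proof}
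Let $k$ be the frequency of $a$ and $l$ that of $h$. We have
\begin{gather*}
(1+|k+l|)^{m-j}\lesssim(1+|k|)^m(1+|l|)^{-j}+(1+|l|)^{m-j},\\
\operatorname{sgn}(k+l)\neq\operatorname{sgn}l\ \Longrightarrow\ |k+l|\leq|k|,\\
|(1+i(k+l))^m-(1+il)^m|\lesssim|k|^m+|k|(1+|l|)^{m-1},\\
\Big|\frac{n^2}{(n+|k+l|)^2}-\frac{n^2}{(n+|l|)^2}\Big|\leq\frac{2|k|}{n+|l|}.
\end{gather*}
These give \eqref{eq:prod}--\eqref{eq:commI} by Young's inequality, since $\|\hat f\|_{\ell^1}$ is controlled by $\|f\|_{H^1}$ on $\T$ and by $\|f\|_{H^2}$ on $\T^2$. The divided difference of $e^{in\al}$ is, up to sign, a sum of $|n|$ distinct characters $e^{i(k\al+l\be)}$ with $k+l=n-1$ and $|k|+|l|\leq|n|+1$. Orthogonality gives \eqref{eq:dd}.
\end{proof}

\section{Structure of the equation}\label{sec:str}

Let $Y^m$, $m\geq2$, be a decreasing family of Banach spaces. We call a function $\Phi$ of $u$ \emph{tame in $Y^m$} if, for every integer $m\geq2$ and every $M$, it is smooth from $\Oc\cap X^m$ to $Y^m$, it is Lipschitz on the $H^m$-bounded subsets of $\Oc_M\cap X^m$, and
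\[
\|\Phi(u)\|_{Y^m}\leq C_{m,M}(1+\|u\|_{H^m})\qquad\forall u\in\Oc_M\cap X^m .
\]
We write $\Tc_0$ and $\Tc_1$ for the maps which are tame in $H^m(\T)$ and $H^{m-1}(\T)$, respectively. An operator depending on $u$ is \emph{smoothing} if it is tame in $\mathcal L(H^1,H^m)$.

A tame map is bounded in $Y^2$ on $\Oc_M$. Lemma~\ref{lem:four} therefore yields the following rules. Multiplication by $a\in\Tc_0$ preserves $\Tc_0$, $\Tc_1$, and, on either side, the class of smoothing operators. The commutator $[\Hb,a]$ is smoothing. Smoothing operators, as well as $\p_\al^{-1}$, map $\Tc_1$ into $\Tc_0$. By the Moser composition estimate, exponentials of maps tame in $H^m(\T)$ or $H^m(\T^2)$ are tame, and so are their reciprocals if these are uniformly bounded on each $\Oc_M$.

The goal of this section is the following proposition.

\begin{prop}\label{prop:str}
The map $\Nc$ is well defined on $\Oc$, and $\Nc(u)=L(u)u+R(u)$, where $R\in\Tc_0$ and
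\begin{equation}\label{eq:L}
L(u)v\coloneqq\big(a_1\p_\al v_1+b_1\La v_2,\ a_2\p_\al v_2+b_2\La v_1\big).
\end{equation}
The coefficients are real, belong to $\Tc_0$, and are given by
\[
a_1=c,\qquad a_2=c-\frac{A\ga}{\ell^2},\qquad b_1=\frac1{2\ell^2},\qquad b_2=\frac{\ga^2}{2\ell^2}.
\]
At a flat sheet $\bar u=(0,\bar\ga)$, we have $c=0$, $R(\bar u)=0$, and $R'(\bar u)v=(0,-2Agv_1)$.
\end{prop}

By \eqref{eq:commD}, and since multiplication by an $H^2$ function is bounded on $H^{-1}$, the proposition has the following consequence.

\begin{cor}\label{cor:str}
For $m\geq2$, we have $D^m\Nc(u)=L(u)D^mu+R_m(u)$. The map $R_m\coloneqq[D^m,L(u)]u+D^mR(u)$ is Lipschitz from the $H^m$-bounded subsets of $\Oc_M\cap X^m$ to $L^2$. For $u,u'\in\Oc_M$,
\begin{gather*}
\|R_m(u)\|\leq C(1+\|u\|_{H^m}),\qquad \|L(u)v\|_{H^{-1}}\leq C\|v\|,\\
\|(L(u)-L(u'))v\|\leq C\|u-u'\|_{H^2}\|v\|_{H^1}.
\end{gather*}
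\end{cor}

\subsection{The Birkhoff--Rott operator}
By \eqref{eq:z}, the functions $z_\al^{\pm1}$, $\ell^{\pm2}$, and $p\coloneqq z-\al=\p_\al^{-1}(z_\al-1)$ are in $\Tc_0$. So are $Z\coloneqq e^{iz}$ and $Z_\al=iz_\al Z$. Since
\begin{equation}\label{eq:qZ}
q(\al,\be)=e^{-i(p(\al)+p(\be))/2}\,\frac{Z(\al)-Z(\be)}{e^{i\al}-e^{i\be}},
\end{equation}
Lemma~\ref{lem:four} shows that $q$ and $1/q$ are tame in $H^m(\T^2)$, and that $\nabla q/q$ is tame in $H^{m-1}(\T^2)$.

The Lipschitz bound for $q$ in $H^2(\T^2)\subset L^\infty$ uses only bounds for $\|\theta\|_{H^2}$ and $\ell$. Hence $\Oc$ is open, $[\cdot]$ is continuous on it, and for every $M$ there is $\delta_M\in(0,1]$ such that
\begin{equation}\label{eq:open}
u\in\Oc_M,\quad u'\in X^2,\quad\|u'-u\|_{H^2}\leq\delta_M\quad\Longrightarrow\quad u'\in\Oc_{M+1}.
\end{equation}

Define
\[
\Sc h\coloneqq\frac1\pi\int_\T\frac{\p_\al q}q\,h(\be)\,d\be,\qquad
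\Sc_0h\coloneqq-\frac1\pi\int_\T\frac{\p_\be q}q\,h(\be)\,d\be,
\]
and let $\Kc h\coloneqq\Im\Sc h$ for real $h$.

\begin{lemma}\label{lem:S}
The operators $\Sc,\Sc_0,\Kc$ are smoothing, $\Sc$ is bounded from $L^2$ to $H^1$ uniformly on $\Oc_M$, and
\begin{equation}\label{eq:Bid}
z_\al\Bc h=(\Hb+\Sc)h,\qquad \Bc(z_\al h)=(\Hb+\Sc_0)h,\qquad \p_\al\Bc(z_\al h)=(\Hb+\Sc)h_\al .
\end{equation}
In particular, $2w\cdot z_\al=\Kc\ga$.
\end{lemma}

\begin{proof}
The first two identities follow by taking logarithmic derivatives in \eqref{eq:q}. An integration by parts gives $\p_\al\Sc_0h=\Sc h_\al$, and hence the third. By Cauchy--Schwarz,
\[
\|\Sc h\|_{H^{m-1}}\lesssim\|\nabla q/q\|_{H^{m-1}(\T^2)}\|h\|,\qquad
\|\Sc_0h\|_{H^m}\lesssim\|\nabla q/q\|_{H^{m-1}(\T^2)}\|h\|_{H^1}.
\]
Thus $\Sc_0$ is smoothing. The first two identities imply $\Sc h=z_\al[\Hb,z_\al^{-1}]h+z_\al\Sc_0(h/z_\al)$, so $\Sc$ and $\Kc$ are smoothing too. Finally, $2w\cdot z_\al=\Im(z_\al\Bc\ga)=\Kc\ga$.
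\end{proof}

The next lemma is classical (cf.\ \cite{BMO82}). We include the proof for the sake of the uniform bound.

\begin{lemma}\label{lem:inv}
For $u\in\Oc_M$, the operator $1+A\Kc$ is invertible on $L^2$ and on $H^1$, and the norm of its inverse is at most $C_M$.
\end{lemma}

\begin{proof}
Since $\Kc$ is compact on $L^2$, invertibility follows from injectivity. Suppose that $h+A\Kc h=0$. Then $h\in H^1$, so $h$ is H\"older continuous. Let $V=\nabla^\perp\Psi$ be the velocity induced by the vorticity $h\,d\al$, where
\[
\Psi(\zeta)\coloneqq\frac1{2\pi}\int_\T h(\be)\log\Big|\sin\frac{\zeta-z(\be)}2\Big|\,d\be .
\]
The function $\Psi$ is continuous across the curve, and it is harmonic in the period cells $\mathcal D_+$ above and $\mathcal D_-$ below. As $\Im\zeta\to\pm\infty$, $V$ tends to $\mp\av h/2$ exponentially fast. By the Plemelj formulas, the traces satisfy $V_\pm\cdot z_\al=\frac12(\Kc h\mp h)$.

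The circulation of $V_\pm$ along the curve equals its value at infinity, so $\av{\Kc h}=0$. Hence $\av h=0$, both circulations vanish, and $\Psi$ is bounded. Green's formula gives
\[
\int_{\mathcal D_\pm}|V|^2=\pm\int_\T\Psi(z)\,V_\pm\cdot z_\al\,d\al .
\]
The equation for $h$ reads $(1-A)V_+\cdot z_\al=(1+A)V_-\cdot z_\al$. Therefore
\[
(1-A)\int_{\mathcal D_+}|V|^2+(1+A)\int_{\mathcal D_-}|V|^2=0,
\]
and $V$ vanishes on at least one side. Then $\Psi$ is constant on the curve, and Green's formula shows that $V$ vanishes on the other side as well. So $h=(V_--V_+)\cdot z_\al=0$.

Every sequence in $\Oc_M$ has a subsequence which converges weakly in $H^2$. Along it, $q$ converges in $L^\infty\cap H^1(\T^2)$ by compactness. The limit thus lies in $\Oc_M$, and $\Kc$ converges in $\mathcal L(L^2)$. This proves the uniform bound on $L^2$. The bound on $H^1$ follows because $\Kc$ maps $L^2$ to $H^1$.
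\end{proof}

\subsection{The principal part}
We first write down $F$ and $G$. Put
\[
U\coloneqq w+cz_\al,\qquad\nu\coloneqq\ga/z_\al,\qquad\lambda\coloneqq\av{\Re\xi},\qquad\Theta\coloneqq\Im\xi+c\theta_\al .
\]
By \eqref{eq:c}, $U_\al=z_\al(\lambda+i\Theta)$. So \eqref{eq:kin} gives
\begin{equation}\label{eq:F}
F=\Theta-\av\Theta .
\end{equation}
Conversely, the derivative of $z_\al$ in \eqref{eq:z} in the direction $F$ has the form $z_\al(i\Theta+\mathrm{const})$. It has mean zero, as does $U_\al$, and $\av{z_\al}=1$, so it equals $U_\al$. Thus \eqref{eq:kin} is recovered from \eqref{eq:F} once $\av{z-\al}$ is moved with velocity $\av U$. In the same way, \eqref{eq:zspde} is recovered from \eqref{eq:spde} by taking $d\av{z-\al}=\av U\,dt+\ep\,dW$.

When $\p_tz=U$, we have $\p_tq/q=\frac12(U(\al)-U(\be))\cot\frac12(z(\al)-z(\be))$. Integrating by parts, we find $(\p_t\Sc_0)\nu=[U,\Bc]\nu_\al$. We now differentiate $\Bc\ga=(\Hb+\Sc_0)\nu$ in time and use $z_\al\p_t\nu=\p_t\ga-\nu U_\al$ to obtain
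\begin{equation}\label{eq:Xi}
2\,\p_tw\cdot z_\al=\Kc\p_t\ga+\Im\Xi,\qquad \Xi\coloneqq[U,\Hb+\Sc]\nu_\al-(\Hb+\Sc)\big(\ga(\lambda+i\Theta)\big).
\end{equation}
Expand \eqref{eq:dyn}, noting that $\frac12|w|^2+c\,w\cdot z_\al=U\cdot w-\frac12|w|^2$ and $z_\al\cdot w_\al=\ell^2\Re\xi$. The terms $2Aw\cdot U_\al$ cancel, and we are left with
\begin{equation}\label{eq:G}
(1+A\Kc)G=\Gc\coloneqq(c\ga)_\al+A\Big(2c\ell^2\Re\xi-\frac{\ga\ga_\al}{2\ell^2}-2g\Im z_\al-\Im\Xi\Big).
\end{equation}
By Lemma~\ref{lem:inv}, formulas \eqref{eq:F} and \eqref{eq:G} define $\Nc$ on $\Oc$.

\begin{proof}[Proof of Proposition~\ref{prop:str}]
Write $\Phi\equiv\Phi'$ if $\Phi-\Phi'\in\Tc_0$. For $a\in\Tc_0$ and $h\in\Tc_1$, we have
\begin{equation}\label{eq:rule}
(\Hb+\Sc)(ah)\equiv\Hb(ah)\equiv a\Hb h .
\end{equation}
By \eqref{eq:Bid}, $w\in\Tc_0$. Consequently $\xi,\Theta\in\Tc_1$ and $c,\lambda,U\in\Tc_0$.

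Since $\nu_\al=(\ga_\al-i\ga\theta_\al)/z_\al$, the last identity in \eqref{eq:Bid} gives
\begin{equation}\label{eq:wal}
2i\,\bar w_\al=(\Hb+\Sc)\nu_\al\equiv\frac{\La\ga-i\ga\La\theta}{z_\al}.
\end{equation}
Dividing by $2i\bar z_\al$ and conjugating, we get $\xi\equiv(-\ga\La\theta+i\La\ga)/2\ell^2$. Hence
\[
c_\al\equiv-\Re\xi\equiv\frac{\ga\La\theta}{2\ell^2},\qquad F\equiv\Theta\equiv c\theta_\al+\frac{\La\ga}{2\ell^2}.
\]
This is the first row of \eqref{eq:L}.

By \eqref{eq:rule}, the commutator in \eqref{eq:Xi} is in $\Tc_0$, and
\[
-\Im\Xi\equiv\ga\Hb\Theta\equiv c\ga\La\theta-\frac{\ga\ga_\al}{2\ell^2}.
\]
We insert this in \eqref{eq:G}. The term $c\ga\La\theta$ cancels against $2c\ell^2\Re\xi\equiv-c\ga\La\theta$, so that
\[
\Gc\equiv\Big(c-\frac{A\ga}{\ell^2}\Big)\ga_\al+\frac{\ga^2}{2\ell^2}\La\theta .
\]
By Lemma~\ref{lem:inv} and the resolvent identity, $G$ is smooth from $\Oc$ to $H^1$, and it is bounded and Lipschitz on $\Oc_M$. As $\Kc$ is smoothing, it follows that $\Kc G\in\Tc_0$. Thus $G\equiv\Gc$, which is the second row of \eqref{eq:L}.

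At $u=\bar u$, we have $z=\al$ and $q=1$, and $w,c,\xi,\nu_\al,\Theta,G$ all vanish. So do $\Sc$ and the commutators $[\Hb,a]$ used above, because each $a$ is then constant. By \eqref{eq:wal}, the first variations of $\lambda$ and $\av\Theta$ at $\bar u$ are zero. Apart from the gravity term, each term discarded above either contains $\lambda$ or $\av\Theta$ as a factor, or contains an operator vanishing at $\bar u$ applied to a function vanishing at $\bar u$. Its first variation is therefore zero. The first variation of $\Im z_\al$ is $\theta$, and the formula for $R'(\bar u)$ follows.
\end{proof}

\section{Local well-posedness}\label{sec:lwp}

\subsection{The corrected energy estimate}
Let $P$ be the identity or one of the projections $P_N$. Let $u$ be a continuous adapted $X^2$-valued solution of
\begin{equation}\label{eq:gal}
du=P\Nc(u)\,dt+\ep\,\Pi u_\al\circ dW,
\end{equation}
and let $\tau\leq T$ be a stopping time such that $u^t\in\Oc_M$ for $t\leq\tau$. We consider the linear equation
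\begin{equation}\label{eq:lin}
dv=P\big(L(u)v+f\big)\,dt+\ep\,\Pi v_\al\circ dW,\qquad Pv=v .
\end{equation}
Both equations are understood in the form \eqref{eq:mild}, the second as an identity in $H^{-1}$.

\begin{prop}\label{prop:lin}
Let $v,f,h$ be progressively measurable, with $v^0$ deterministic and $\E\sup_{t\leq\tau}\|v^t\|^2+\E\int_0^\tau(h^t)^2dt<\infty$. Suppose that \eqref{eq:lin} holds on $[0,\tau]$ and that $\|f^t\|\leq\kappa\|v^t\|+h^t$ for a constant $\kappa\geq0$. Then $v$ has continuous paths in $L^2$, and
\begin{equation}\label{eq:linest}
\E\sup_{t\leq\tau}\|v^t\|^2\leq Ce^{C(1+\ep^{-2}+\kappa)T}\Big(\|v^0\|^2+\E\int_0^\tau(h^t)^2\,dt\Big),
\end{equation}
where $C$ depends only on $A,g,M$.
\end{prop}

\begin{proof}
Assume first that $v$ has continuous paths in $H^1$, which is automatic if $P=P_N$. Put
\[
b\coloneqq b_1+b_2=\tfrac12(1+\ga^2)\,|\av{e^{i\theta}}|^2 .
\]
The noise acts neither on $\ga$ nor on $\av{e^{i\theta}}$, and $\Nc$ is bounded in $H^1$ on $\Oc_M$. So $b$ is $C^1$ in time, and
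\begin{equation}\label{eq:b}
\|b\|_{H^2}+\|\p_tb\|_{L^\infty}\leq C\qquad\text{on }[0,\tau].
\end{equation}
The process $\Gamma_{-\ep W}v$ is absolutely continuous in $L^2$ and has the same norm as $v$. Since $b_1$ is independent of $\al$, we obtain
\begin{equation}\label{eq:L2}
\frac d{dt}\|v\|^2=2(\La v_1,bv_2)-\sum_{j=1}^2\big((\p_\al a_j)v_j,v_j\big)+2(f,v).
\end{equation}

Let $C_b$ be a deterministic bound for $\|b\|_{L^\infty}$ on $\Oc_M$. Define
\[
K\coloneqq4C_b\ep^{-2},\qquad J\coloneqq\La^{-1}(1-P_K),\qquad Q\coloneqq(Jv_1,bv_2),\qquad\Ec\coloneqq\|v\|^2+\frac4{\ep^2}Q .
\]
The norm of $J$ on $L^2$ is at most $K^{-1}$, so $\frac12\|v\|^2\leq\Ec\leq\frac32\|v\|^2$. The maps $J:H^{-1}\to L^2$ and $J:L^2\to H^1$ have norm at most $\sqrt2$.

The function $bv_2$ is absolutely continuous in $L^2$. Because $J\p_\al^2=-\La(1-P_K)$, the function $Jv_1$ is an $L^2$-valued It\^o process with
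\[
d(Jv_1)=\Big(JP(Lv+f)_1-\frac{\ep^2}2\La(1-P_K)v_1\Big)dt+\ep J\p_\al v_1\,dW .
\]
The product rule gives
\begin{equation}\label{eq:dQ}
dQ=\Big(-\frac{\ep^2}2\big(\La(1-P_K)v_1,bv_2\big)+\mathsf r\Big)dt+\ep\,(J\p_\al v_1,bv_2)\,dW,
\end{equation}
where
\[
\mathsf r\coloneqq\big(JP(Lv+f)_1,bv_2\big)+\big(Jv_1,(\p_tb)v_2\big)+\big(P(bJv_1),(Lv+f)_2\big).
\]
By \eqref{eq:b} and the bound $\|Lv\|_{H^{-1}}\leq C\|v\|$, we have $|\mathsf r|\leq C\|v\|^2+CK^{-1}\|f\|\|v\|$.

When we add $4\ep^{-2}$ times \eqref{eq:dQ} to \eqref{eq:L2}, the leading terms cancel except for $2(\La P_Kv_1,bv_2)$, which is at most $CK\|v\|^2$. Therefore
\begin{equation}\label{eq:dE}
d\Ec\leq C\big((1+\ep^{-2}+\kappa)\Ec+h^2\big)\,dt+\mathsf m\,dW,\qquad|\mathsf m|\leq C\ep^{-1}\Ec .
\end{equation}
By the Burkholder--Davis--Gundy and Young inequalities,
\[
\E\sup_{s\leq t\wedge\tau}\Big|\int_0^s\mathsf m\,dW\Big|\leq\frac12\E\sup_{s\leq t\wedge\tau}\Ec^s+\frac C{\ep^2}\,\E\int_0^{t\wedge\tau}\Ec^s\,ds .
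\]
Gr\"onwall's lemma now yields \eqref{eq:linest}.

In general, $P$ is the identity and $v$ is continuous in $H^{-1}$. Then $I_nv$ is continuous in $H^1$, and it solves \eqref{eq:lin} with the forcing
\begin{equation}\label{eq:fn}
f_n\coloneqq I_nf+[I_n,L(u)]v .
\end{equation}
By \eqref{eq:commI} and dominated convergence, $\E\int_0^\tau(\|f_n-f\|^2+\|I_nv-v\|^2)\,dt\to0$. The case already proved, applied with $\kappa=0$ to $I_nv-I_{n'}v$, shows that $I_nv$ is Cauchy for the norm on the left of \eqref{eq:linest}. Hence $v$ is continuous in $L^2$. We obtain \eqref{eq:linest} by applying it to $I_nv$, with $h+\kappa\|v-I_nv\|+\|f_n-f\|$ in place of $h$, and letting $n\to\infty$.
\end{proof}

\subsection{Construction of the solution}
Fix $u^0\in\Oc\cap X^m$ with $m\geq3$. Take $N$ so large that $[P_Nu^0]\leq[u^0]+1$, and let $u_N$ solve \eqref{eq:gal} with $P=P_N$ and datum $P_Nu^0$. This is a stochastic differential equation with locally Lipschitz coefficients on an open subset of a finite-dimensional space. Its solution exists for as long as $[u_N]$ stays bounded.

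Let $M>[u^0]+1$. For any integer $n\geq2$, Corollary~\ref{cor:str} and Proposition~\ref{prop:lin}, applied to $v=D^nu_N$, give
\begin{equation}\label{eq:apriori}
\E\sup_{t\leq T\wedge\tau_M(u_N)}\|u_N^t\|_{H^n}^2\leq Ce^{C(1+\ep^{-2})T}\big(1+\|P_Nu^0\|_{H^n}^2\big).
\end{equation}

\begin{lemma}\label{lem:cauchy}
For all $T$ and $M>[u^0]+1$, the supremum of $\|u_N-u_{N'}\|_{H^2}$ over $[0,T\wedge\tau_M(u_N)\wedge\tau_M(u_{N'})]$ tends to zero in probability as $N,N'\to\infty$.
\end{lemma}

\begin{proof}
Let $N<N'$. The process $v\coloneqq D^2(u_{N'}-u_N)$ solves \eqref{eq:lin} with $u=u_{N'}$, $P=P_{N'}$, and
\begin{equation}\label{eq:fdiff}
f=\big(L(u_{N'})-L(u_N)\big)D^2u_N+R_2(u_{N'})-R_2(u_N)+(1-P_N)D^2\Nc(u_N).
\end{equation}
On the interval in question,
\[
\|f\|\leq C(1+\|u_N\|_{H^3})\|v\|+CN^{-1}(1+\|u_N\|_{H^4}).
\]
Let $\tau$ be the minimum of the endpoint of this interval and the first time that $\|u_N\|_{H^3}\geq B$. By \eqref{eq:apriori} with $n=3$, the probability that $\tau$ precedes the endpoint is $O(B^{-2})$, uniformly in $N,N'$. By Proposition~\ref{prop:lin} and \eqref{eq:apriori} with $n=4$,
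\[
\E\sup_{t\leq\tau}\|v^t\|^2\leq C_{B,T,\ep}\Big(\|(1-P_N)u^0\|_{H^2}^2+N^{-2}\big(1+\|P_Nu^0\|_{H^4}^2\big)\Big).
\]
The right-hand side tends to zero because $u^0\in H^3$. We conclude by letting $B\to\infty$.
\end{proof}

\begin{proof}[Proof of existence and of Theorem~\ref{thm:main}(ii)]
By Lemma~\ref{lem:cauchy} and Borel--Cantelli, there is a subsequence $u_{(j)}\coloneqq u_{N_j}$ such that almost surely, for all large $j$,
\begin{equation}\label{eq:BC}
\|u_{(j+1)}-u_{(j)}\|_{H^2}\leq2^{-j}\qquad\text{on }[0,j\wedge\tau_j(u_{(j)})\wedge\tau_j(u_{(j+1)})].
\end{equation}
Fix an outcome for which this holds. We claim that, given $M$ and $T$, every sufficiently large $j_1$ has the following property.
\begin{itemize}
\item[$(*)$] If $t\leq T$ and $u_{(j)}([0,t])\subset\Oc_M$ for some $j\geq j_1$, then $u_{(i)}([0,t])\subset\Oc_{M+1}$ for all $i\geq j_1$.
\end{itemize}
Indeed, suppose that \eqref{eq:BC} holds from $j_1$ on, that $j_1>\max\{T,M+2\}$, and that $2^{1-j_1}\leq\delta_M$. We argue by induction on $|i-j|$. If the conclusion holds for the indices strictly between $j$ and $i$, then \eqref{eq:BC} gives $\|u_{(i)}-u_{(j)}\|_{H^2}\leq\delta_M$ up to time $t\wedge\tau_{M+2}(u_{(i)})$. By \eqref{eq:open}, $u_{(i)}\in\Oc_{M+1}$ up to that time. This forces $\tau_{M+2}(u_{(i)})>t$ and proves $(*)$.

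Define the stopping time
\[
\tau_*\coloneqq\sup_M\,\liminf_{j\to\infty}\tau_M(u_{(j)}).
\]
It is positive by $(*)$, since $u_{(j_1)}$ stays in $\Oc_{[u^0]+2}$ for a positive time. If $t<\tau_*$, then for some $M$ we have $u_{(j)}([0,t])\subset\Oc_M$ for all large $j$. By \eqref{eq:BC}, $u_{(j)}$ converges in $C([0,t];X^2)$. The limit $u$ is adapted and takes values in $\Oc$. It satisfies \eqref{eq:mild}, because $\Nc:\Oc_M\to H^1$ is Lipschitz.

Suppose that $\tau_*<\infty$ and $u([0,\tau_*))\subset\Oc_M$. Choose $j_1$ so that $(*)$ holds for $T=\tau_*+1$, with both $M+1$ and $M+3$ in place of $M$. For each $t<\tau_*$, we have $u_{(j)}([0,t])\subset\Oc_{M+1}$ for large $j$, and so $u_{(j_1)}([0,t])\subset\Oc_{M+2}$. By continuity, $u_{(j_1)}$ remains in $\Oc_{M+3}$ up to a time $t'\in(\tau_*,\tau_*+1)$. A second use of $(*)$ gives $\tau_*\geq t'$, which is absurd. This proves (ii). It also shows that the stopping times $M\wedge\tau_M(u)$ are strictly smaller than $\tau_*$ and increase to it.

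Finally, $T\wedge\tau_M(u)\leq\tau_{M+2}(u_{(j)})$ for large $j$. By \eqref{eq:apriori} and Fatou's lemma,
\begin{equation}\label{eq:Hm}
\E\sup_{t\leq T\wedge\tau_M(u)}\|u^t\|_{H^m}^2\leq Ce^{C(1+\ep^{-2})T}\big(1+\|u^0\|_{H^m}^2\big).
\end{equation}
Thus Proposition~\ref{prop:lin} applies to $v=D^mu$ and $f=R_m(u)$. It shows that $u$ is continuous in $X^m$ on $[0,\tau_*)$.
\end{proof}

\subsection{Uniqueness and continuous dependence}
Let $u,u'$ be solutions in $X^3$. Let $\tau\leq T$ be a stopping time up to which both are defined and lie in $\Oc_M$, and $\|u\|_{H^3}\leq B$. Then $D^2(u'-u)$ solves \eqref{eq:lin} with coefficients $L(u')$ and a forcing as in \eqref{eq:fdiff}, without the last term. Proposition~\ref{prop:lin} gives
\begin{equation}\label{eq:weak}
\E\sup_{t\leq\tau}\|(u'-u)^t\|_{H^2}^2\leq C_{B,T,\ep}\,\|(u'-u)^0\|_{H^2}^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i), (iii), (iv)]
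For equal data, \eqref{eq:weak} and localization show that $u'=u$ on $[0,\tau'\wedge\tau_*)$. On $\{\tau_*<\tau'\}$, the quantity $[u]$ would then be bounded on $[0,\tau_*)$, contrary to (ii). This proves (i).

For (iii), fix $M>[u^0]$ and $B>\|u^0\|_{H^m}$, and assume without loss of generality that $\delta\leq\delta_M$. Set
\[
\tau\coloneqq T\wedge\tau_M(u)\wedge\inf\{t:\|u^t\|_{H^m}\geq B\},\qquad
s_j\coloneqq\tau\wedge\inf\{t:\|u_j^t-u^t\|_{H^m}\geq\delta\}.
\]
For large $j$, the solution $u_j$ lies in $\Oc_{M+1}$ and is bounded by $B+1$ in $H^m$ up to time $s_j$. In particular, $s_j<\tau_{*,j}$ by (ii).

Let $v\coloneqq D^mu$, and let $f_n$ be given by \eqref{eq:fn} with $f=R_m(u)$. The process $y\coloneqq D^mu_j-I_nv$ solves \eqref{eq:lin} with coefficients $L(u_j)$ and forcing
\[
\big(R_m(u_j)-R_m(u)\big)+\big(R_m(u)-f_n\big)+\big(L(u_j)-L(u)\big)I_nv .
\]
By Corollary~\ref{cor:str}, the norm of this forcing is at most
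\[
C_B\|y\|+C_B\|v-I_nv\|+\|R_m(u)-f_n\|+C_B\,n\,\|u_j-u\|_{H^2}.
\]
We apply Proposition~\ref{prop:lin} on $[0,s_j]$. Letting $j\to\infty$ removes the last term, by \eqref{eq:weak}. We then let $n\to\infty$, noting that $\E\sup_{t\leq\tau}\|v^t-I_nv^t\|^2\to0$ because $v$ is bounded and continuous. The result is
\[
\E\sup_{t\leq s_j}\|u_j^t-u^t\|_{H^m}^2\longrightarrow0 .
\]
So, with probability tending to one, the distance does not reach $\delta$ on $[0,s_j]$, and $s_j=\tau$. Since $\PP(\tau<T<\tau_*)\to0$ as $M,B\to\infty$, this proves (iii).

For (iv), let $M\coloneqq[u^0]$ and $\tau\coloneqq t\wedge\tau_{M+2}(u)$. If $\tau_*\leq t$, then $[u^\tau]=M+2$. The quantity $[\cdot]$ is invariant under $\Gamma_y$, so \eqref{eq:open} and \eqref{eq:mild} give
\[
\delta_M\leq\|\Gamma_{-\ep W^\tau}u^\tau-u^0\|_{H^2}\leq Ct\Big(1+\sup_{s\leq\tau}\|u^s\|_{H^3}\Big).
\]
Now use Chebyshev's inequality and \eqref{eq:Hm} with $m=3$.
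\end{proof}

\section{Lifespan and vanishing noise}\label{sec:life}

\subsection{Nearly flat sheets}
Near a flat sheet, the only quadratic terms in the energy identity are off-diagonal. For strong noise we can correct all of them, at all frequencies.

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
By Proposition~\ref{prop:str}, there is $r_0>0$ such that the closed $X^2$-ball of radius $r_0$ about $\bar u$ lies in some $\Oc_M$, and such that on this ball
\[
\|R(u)-R'(\bar u)(u-\bar u)\|_{H^2}\leq C\|u-\bar u\|_{H^2}^2 .
\]
Put $r\coloneqq\min\{r_0,\ep^{-2}\}$. We may assume that $\|u^0-\bar u\|_{H^2}<r$, since otherwise the claim is trivial. Let $v\coloneqq D^2(u-\bar u)$ and $\tau\coloneqq t\wedge\inf\{s:\|v^s\|\geq r\}$. Then $v_1$ has mean zero, and $v$ is continuous in $H^1$. Up to time $\tau$, the coefficients of $L(u)$ are within $Cr$ of constants in $H^2$. By \eqref{eq:commD}, $v$ solves \eqref{eq:lin} with
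\[
f=(0,-2Agv_1)+f',\qquad\|f'\|\leq Cr\|v\| .
\]
We claim that
\begin{equation}\label{eq:flat}
\E\sup_{s\leq\tau}\|v^s\|^2\leq Ce^{Ct/\ep^2}\|v^0\|^2 .
\end{equation}
For $\ep$ below any fixed threshold, this is Proposition~\ref{prop:lin}.

For large $\ep$, identity \eqref{eq:L2} becomes
\[
\frac d{dt}\|v\|^2=2(\La v_1,bv_2)-4Ag\,(v_1,v_2)+O(r\|v\|^2).
\]
We use the energy
\[
\Ec\coloneqq\|v\|^2+\frac4{\ep^2}\Big((\La^{-1}v_1,bv_2)-2Ag\,(\La^{-2}v_1,v_2)\Big),
\]
which lies between $\frac12\|v\|^2$ and $\frac32\|v\|^2$ when $\ep$ is large. We compute the differentials of the two correctors as in \eqref{eq:dQ}. Their It\^o corrections contribute $-2(\La v_1,bv_2)+4Ag(v_1,v_2)$ to the drift of $\Ec$, and their other drift terms contribute $O(\ep^{-2}\|v\|^2)$. As $r\leq\ep^{-2}$, we obtain
\[
d\Ec\leq C\ep^{-2}\Ec\,dt+\mathsf m\,dW,\qquad|\mathsf m|\leq C\ep^{-1}\Ec .
\]
The argument following \eqref{eq:dE} gives \eqref{eq:flat}.

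If $\tau_*\leq t$, then $\|v^\tau\|=r$ by Theorem~\ref{thm:main}(ii). The theorem follows from \eqref{eq:flat}, Chebyshev's inequality, and the bound $r^{-2}\leq C(1+\ep^4)$.
\end{proof}

\subsection{Analytic data}
For $0\leq\sigma\leq1$, let $\|\cdot\|_{s,\sigma}$ be the $H^s$ norm with the additional Fourier weight $e^{\sigma(1+|k|)}$. On $\T^2$ we take $|k|=|k_1|+|k_2|$. The weight is submultiplicative, so the proofs of \eqref{eq:prod} and \eqref{eq:dd} apply to these norms, uniformly in $\sigma$. In this subsection, constants may depend on $u^0$.

\begin{lemma}\label{lem:an}
Let $u^0\in\Oc$ be real analytic. There are $\sigma_0,r,C_0>0$ such that for $0\leq\sigma\leq\sigma_0$,
\[
\|\Nc(u)\|_{1,\sigma}\leq C_0,\qquad\|\Nc(u)-\Nc(u')\|_{1,\sigma}\leq C_0\|u-u'\|_{2,\sigma}
\]
whenever $u,u'\in\bigcup_{y\in\R}\{u\in X^2:\|u-\Gamma_yu^0\|_{2,\sigma}<r\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:open}, this union lies in some $\Oc_M$ if $r$ is small. Choose $\sigma_0$ so that $\|u^0\|_{2,\sigma_0}<\infty$. By \eqref{eq:z} and \eqref{eq:qZ}, the maps $z_\al^{\pm1}$ and $q$ are bounded and Lipschitz on the union for the norms $\|\cdot\|_{2,\sigma}$.

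At $u^0$, the function $q$ is real analytic and nowhere zero. After decreasing $\sigma_0$, we thus have $\|1/q\|_{2,\sigma_0}<\infty$ at $u^0$, and this norm is unchanged by $\Gamma_y$. After decreasing $r$, a Neumann series shows that $1/q$ is also bounded and Lipschitz on the union. Since
\[
\|\Sc h\|_{1,\sigma}\lesssim\|q\|_{2,\sigma}\|1/q\|_{2,\sigma}\|h\|,
\]
the same holds for $\Sc$, as an operator from $L^2$ to the algebra with norm $\|\cdot\|_{1,\sigma}$.

By \eqref{eq:c} and \eqref{eq:Bid}--\eqref{eq:wal}, $F$ and $\Gc$ are built from $u$, $u_\al$, and $z_\al^{\pm1}$ using only sums, products, complex conjugation, means, and the operators $\p_\al^{-1},\Hb,\Sc$. They therefore satisfy the stated bounds. So does $G=\Gc-A\Kc G$, because $G$ is bounded and Lipschitz in $L^2$ by Proposition~\ref{prop:str}.
\end{proof}

We use the abstract Cauchy--Kovalevskaya theorem of Nishida \cite{Nis77} in the following form. Let $(B_\sigma,|\cdot|_\sigma)$, $0<\sigma\leq\sigma_0$, be a decreasing scale of Banach spaces. Suppose that for all $\sigma'<\sigma$, the map $\Phi(t,x)$ is continuous from $[0,1]\times\{|x|_\sigma<r\}$ to $B_{\sigma'}$, and that
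\[
|\Phi(t,0)|_{\sigma'}\leq\frac C{\sigma_0-\sigma'},\qquad|\Phi(t,x)-\Phi(t,x')|_{\sigma'}\leq\frac{C|x-x'|_\sigma}{\sigma-\sigma'} .
\]
Then $\dot x=\Phi(t,x)$, $x(0)=0$, has a solution in $C^1([0,T_0];B_{\sigma_0/2})$ with $|x|_{\sigma_0/2}<r$, where $T_0>0$ depends only on $C,r,\sigma_0$.

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
For a continuous path $y:[0,1]\to\R$, consider
\begin{equation}\label{eq:path}
\p_t\tilde u=\Gamma_{-y^t}\,\Nc(\Gamma_{y^t}\tilde u),\qquad\tilde u^0=u^0 .
\end{equation}
We have $\|\cdot\|_{2,\sigma'}\leq(\sigma-\sigma')^{-1}\|\cdot\|_{1,\sigma}$, and each $\Gamma_y$ is an isometry. By Lemma~\ref{lem:an}, Nishida's theorem applies to $x=\tilde u-u^0$, with constants independent of $y$. It gives a solution on a fixed interval $[0,T_0]$ with $\|\tilde u-u^0\|_{2,\sigma_0/2}<r$. We shrink $T_0$ so that
\[
\sigma^t\coloneqq\frac{\sigma_0}4-(C_0+1)t\geq\frac{\sigma_0}8\qquad\text{on }[0,T_0].
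\]

Let $\tilde u,\tilde u'$ be such solutions for two paths $y,y'$, and put $v\coloneqq\tilde u-\tilde u'$. For $\sigma\leq\sigma_0/4$, we have $\|(\Gamma_y-\Gamma_{y'})f\|_{s,\sigma}\leq C|y-y'|\,\|f\|_{s,\sigma_0/2}$. Lemma~\ref{lem:an} therefore gives
\[
\|\p_tv\|_{1,\sigma}\leq C_0\|v\|_{2,\sigma}+C|y^t-y'^t| .
\]
Consequently,
\[
\frac12\frac d{dt}\|v\|_{3/2,\sigma^t}^2\leq-(C_0+1)\|v\|_{2,\sigma^t}^2+\|v\|_{2,\sigma^t}\|\p_tv\|_{1,\sigma^t}\leq C|y^t-y'^t|^2,
\]
and for every $m$ and $t\leq T_0$,
\begin{equation}\label{eq:pathlip}
\|\tilde u^t-\tilde u'^t\|_{H^m}\leq C_m\sup_{s\leq t}|y^s-y'^s| .
\end{equation}
In particular, $\tilde u^t$ is a continuous function of the restriction of $y$ to $[0,t]$.

Taking $y=\ep W$, we see that $\Gamma_{\ep W}\tilde u$ is adapted and solves \eqref{eq:mild} on $[0,T_0]$. By Theorem~\ref{thm:main}(i) and (ii), it coincides with $u$, and $\tau_*>T_0$. Taking $y'=0$ gives the deterministic solution $u_{\mathrm E}$. The theorem follows from \eqref{eq:pathlip} and the bound $\|\Gamma_{\ep W^t}\tilde u^t-\tilde u^t\|_{H^m}\leq C_m\ep|W^t|$.
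\end{proof}

\end{document}
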